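\documentclass[leqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ohat}{\widehat{\mathcal{O}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
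\newcommand{\MM}{\mathcal{M}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\ybar}{\bar{y}}
\newcommand{\subc}{\mathrm{sc}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}

\title{Reconstruction of $p$-adic varieties from their de Jong fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$. We prove versions of Grothendieck's section and Hom conjectures for all quasi-projective $K$-varieties, with de Jong's fundamental group of the analytification in place of the \'etale fundamental group. If the source is seminormal, every continuous Galois-compatible homomorphism between these groups is a limit of conjugates of the homomorphism induced by a unique analytic morphism. For a natural completion of de Jong's group no limits are needed, and one obtains a fully faithful functor. In particular, a quasi-projective variety has a rational point if and only if its de Jong fundamental group has a Galois section. Along the way we show that connected coverings of $p$-adic Stein spaces are Stein.
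\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $K$ be a finite extension of $\Qp$, with absolute Galois group $G_K$. In his letter to Faltings \cite{Gro}, Grothendieck predicted that for suitable `anabelian' varieties $Y$, the \'etale fundamental group and its map to the Galois group of the base determine the rational points of $Y$ (the \emph{section conjecture}) and the dominant morphisms to $Y$ (the \emph{Hom conjecture}). The letter concerns finitely generated fields, but both predictions have been studied intensively over $K$. For general varieties they are false. Projective space is geometrically simply connected, a conic without rational points has a section, and a nonzero abelian variety over $K$ has sections that do not come from points. One is led to ask whether there is a finer fundamental group for which \emph{every} variety is anabelian. The purpose of this paper is to answer this question for quasi-projective varieties over $K$.

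The group we use is de Jong's \cite{dJ}. For a geometrically connected $K$-analytic space $Y$, it is the topological group $\Pi_Y$ classifying maps to $Y$ that are, locally on $Y$, disjoint unions of finite \'etale covers. There is a surjection $\Pi_Y\to G_K$ with kernel $\Delta_Y$, and a morphism $F\colon X\to Y$ induces a homomorphism $F_*\colon\Pi_X\to\Pi_Y$ over $G_K$, well-defined up to $\Delta_Y$-conjugacy.

Two points have to be taken into account in formulating a theorem. First, coverings do not distinguish a space from its seminormalization, so the source $X$ should be seminormal. Second, $\Pi_Y$ is not compact, so conjugacy classes are not automatically closed. We deal with the second point in two ways. One is to pass to closures in the topology of pointwise convergence. The other is to replace $\Pi_Y$ by a completion $\Pi_Y^{\subc}$ (Definition~\ref{def:sc}), which still sees all finite covers, all Galois coverings, and all $\Qp$-local systems. Write $\Hom^{\out}_{G_K}$ for continuous homomorphisms over $G_K$, modulo conjugation by the kernel of the map from the target to $G_K$.

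\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be geometrically connected $K$-analytic spaces. Assume that $X$ is seminormal, and that $Y$ is either Stein or the analytification of a quasi-projective $K$-scheme.
\begin{enumerate}
\item Every continuous homomorphism $\Pi_X\to\Pi_Y$ over $G_K$ is a limit of $\Delta_Y$-conjugates of $F_*$ for exactly one morphism $F\colon X\to Y$.
\item The natural map
\[
\Hom_K(X,Y)\to\Hom^{\out}_{G_K}(\Pi_X^{\subc},\Pi_Y^{\subc})
\]
is bijective.
\item If both spaces are seminormal and each is Stein or quasi-projective, then the natural map
\[
\Isom_K(X,Y)\to\Isom^{\out}_{G_K}(\Pi_X,\Pi_Y)
\]
is bijective.
\end{enumerate}
\end{theorem}

No openness condition is imposed on the homomorphisms. For projective varieties, GAGA turns the morphisms into algebraic ones. Thus seminormal geometrically connected projective $K$-varieties form a full subcategory of the category of topological groups over $G_K$ and outer homomorphisms. For instance, (3) identifies the outer automorphism group of $\Pi_{\PP^n}$ over $G_K$ with $\mathrm{PGL}_{n+1}(K)$. Taking $X$ to be a point gives a section conjecture in all dimensions.

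\begin{corollary}\label{cor:sections}
Let $Y$ be a geometrically connected quasi-projective $K$-scheme.
\begin{enumerate}
\item The set $Y(K)$ is in natural bijection with the set of conjugacy classes of continuous sections of $\Pi^{\subc}_{Y^{\an}}\to G_K$.
\item The map $\Pi_{Y^{\an}}\to G_K$ has a continuous section if and only if $Y(K)\neq\varnothing$.
\item A conjugacy class of sections of $\pi_1^{\textup{\'et}}(Y)\to G_K$ comes from a rational point if and only if it contains the image of a continuous section of $\Pi_{Y^{\an}}\to G_K$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:main} has an analytic part and an arithmetic part. The analytic part supplies enough functions on coverings. It rests on the following counterpart of a classical theorem of Stein \cite{Stein}.

\begin{theorem}[see Theorem~\ref{thm:stein}]
Over a complete extension of $\Qp$, every connected covering of a Stein space is Stein.
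\end{theorem}

The arithmetic part shows that a Galois section can evaluate functions. We encode a function $f$ by a cohomology class $c(f)$ with coefficients in a two-dimensional Galois representation that is Hodge--Tate but not de Rham. The cup product of $c(f)$ and $c(g)$ depends only on $fg$. Together with local Tate duality, this forces evaluation along a section to be a ring homomorphism.

\subsection*{Earlier work}

For the profinite group, Mochizuki \cite{Moc} proved the Hom conjecture for open homomorphisms to hyperbolic curves over sub-$p$-adic fields. The use of Hodge--Tate theory to extract geometry from fundamental groups is due to him. Schmidt and Stix \cite{SS} obtained higher-dimensional results using \'etale homotopy types. The birational $p$-adic section conjecture was proved by Koenigsmann \cite{Koe} and refined by Pop \cite{Pop}, and Sa\"idi \cite{Saidi} studied sections for affinoid curves. A recent preprint \cite{OpenAI} proves the $p$-adic section conjecture for proper curves of genus at least $2$. These theorems concern special classes of varieties or function fields, as they must. We do not use them, and we do not reprove them.

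The known results that apply to all varieties use the whole \'etale topos, and only those morphisms of topoi that preserve closed points. They are due to Voevodsky \cite{Voe}, Carlson--Haine--Wolf \cite{CHW}, and, over sub-$p$-adic fields, Carlson--Stix \cite{CS}. Theorem~\ref{thm:main} uses a single group and has no condition on points. Recovering functions from Kummer classes is part of Voevodsky's method. From \cite{CHW} we take two devices: descent from a regular scheme to a seminormal source, and testing at closed points that a map on functions respects the ring structure.

That $\Pi_Y$ is large even for $Y=\PP^n$ was discovered by de Jong, using the period map of Gross and Hopkins \cite{GH}. Howe \cite{Howe1,Howe2} pulled this covering back to other varieties to show that their geometric de Jong groups are large, and non-abelian in the case of abelian varieties. We use the same pullback. Our proof of the Stein property adapts the bump method of complex analysis \cite{AG}. Cup products as obstructions to sections appear, for example, in \cite{Pop,Wic}. Pairing with $\log\chi$ is familiar from Kato's explicit reciprocity laws \cite{Kato}, and the constant in Lemma~\ref{lem:normalization} is Fontaine's obstruction to being de Rham \cite{Fon}.

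\begin{remark*}
We do not know whether the conjugacy class of $F_*$ in Theorem~\ref{thm:main}(1) is always closed. For $\Pi_Y$ itself, we therefore claim a bijection with conjugacy classes only in the case of isomorphisms.
\end{remark*}

\subsection*{Linear overview}

Section~\ref{sec:background} recalls de Jong's group, defines its completion, and explains how a homomorphism pulls back torsors. Section~\ref{sec:stein} proves that coverings of Stein spaces are Stein, and that quasi-projective varieties have Stein coverings. Section~\ref{sec:reciprocity} constructs the classes $c(f)$ and proves the reciprocity law. These ingredients are combined in Section~\ref{sec:proof}.

\subsection*{Notational conventions}

\begin{enumerate}
\item We fix an algebraic closure $\Kbar$ with completion $C$, and normalize $|p|=p^{-1}$. The letter $L$ denotes a finite extension of $K$ inside $\Kbar$.
\item An \emph{analytic space} is a good, separated, strictly analytic Berkovich space of finite dimension. Base points of a $K$-analytic space $Y$ are geometric points of $Y_C$.
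\item An analytic space is \emph{seminormal} if the algebras of its affinoid domains are seminormal. This can be tested on completed local rings at rigid points. It holds for analytifications of seminormal varieties and passes to \'etale covers; see \cite{GT}.
\item A \emph{representation} is a continuous finite-dimensional representation of $G_K$ over $\Qp$. Cohomology of an analytic space with coefficients in a representation, or in $\Ohat$, is taken on the pro-\'etale site of the associated adic space \cite{Sch}. For $\MM(L)$ this is continuous Galois cohomology.
\end{enumerate}

\section{Background on de Jong's fundamental group}\label{sec:background}

In \S\ref{ss:coverings} we introduce the two groups that appear in Theorem~\ref{thm:main}. In \S\ref{ss:torsors} we show that a homomorphism of fundamental groups acts on $H^1$ and respects relations between cup products. Throughout this section, $Y$ is a connected $K$-analytic space with base point $\ybar$.

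\subsection{Coverings and fiber functors}\label{ss:coverings}

\begin{recollection}[{\cite[Theorems 2.9 and 2.10]{dJ}}]\label{rec:dJ}
A morphism $N\to Y$ is a \emph{covering} if every point of $Y$ has an open neighborhood $U$ whose preimage is a disjoint union of spaces finite \'etale over $U$. Write $\Cov(Y)$ for the category of disjoint unions of coverings. The group $\Pi_Y$ is the automorphism group of the fiber functor $N\mapsto N_{\ybar}$. Stabilizers of points form a basis of neighborhoods of the identity. The fiber functors at any two geometric points are isomorphic, and $N\mapsto N_{\ybar}$ is an equivalence from $\Cov(Y)$ to the category of discrete $\Pi_Y$-sets. A morphism between connected objects of $\Cov(Y)$ is itself a surjective covering.
\end{recollection}

\begin{observation}
Call an object of $\Cov(Y)$ \emph{constant} if it is a disjoint union of spaces $Y_L$. The action on constant objects defines $\rho\colon\Pi_Y\to G_K$. A rigid point of $Y$ gives a continuous section of $\rho$ over an open subgroup, so $\rho$ is an open map. If $Y$ is geometrically connected, then $\rho$ also has dense image, hence is surjective. In that case the fiber functors at any two base points are isomorphic compatibly with constant objects, which explains why $F_*$ is defined up to $\Delta_Y$-conjugacy.
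\end{observation}

\begin{definition}\label{def:sc}
A subgroup $H$ of a group $H'$ is \emph{commensurated} if all orbits of $H$ on $H'/H$ are finite. An open subgroup $H\subset\Pi_Y$ is \emph{subcommensurated} if there is a chain
\[
H=H_m\subset\cdots\subset H_0=\Pi_Y
\]
with each $H_i$ commensurated in $H_{i-1}$. Let $\Cov^{\subc}(Y)\subset\Cov(Y)$ consist of the objects for which every stabilizer contains a subcommensurated open subgroup. Let $\Pi_Y^{\subc}$ be the automorphism group of the fiber functor of $\Cov^{\subc}(Y)$, again topologized by stabilizers.
\end{definition}

Subcommensurated open subgroups are stable under conjugation, finite intersection, and inverse image by continuous homomorphisms. Hence $\Cov^{\subc}(Y)$ is closed under finite limits, disjoint unions and subobjects, and it is functorial in $Y$. It contains all finite coverings, and in particular $\Pi_Y^{\subc}$ maps to $G_K$.

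\begin{notation}
From now on $\CC$ denotes either $\Cov(Y)$ or $\Cov^{\subc}(Y)$, and $\Pi^{\CC}$ denotes $\Pi_Y$ or $\Pi_Y^{\subc}$ accordingly.
\end{notation}

\begin{lemma}\label{lem:endomorphisms}
Let $w$ be an endomorphism of the fiber functor of $\CC$.
\begin{enumerate}
\item On any finite set of points of fibers, $w$ agrees with some $\gamma\in\Pi_Y$. In particular $w$ is injective, and $\Pi_Y$ has dense image in $\Pi_Y^{\subc}$. If $w$ is the identity on constant objects, one can take $\gamma\in\ker(\rho)$.
\item If $\CC=\Cov^{\subc}(Y)$, then $w$ is an automorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $H$ be the joint stabilizer of the points. Then $\Pi_Y/H$ is the fiber of an object of $\CC$. By naturality, any $\gamma$ with $w(H)=\gamma H$ works. If $w$ is the identity on $G_K/\rho(H)$, then $\rho(\gamma)\in\rho(H)$, so we can modify $\gamma$ by an element of $H$.

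For (2), it suffices to show by induction that $w$ is surjective on $\Pi_Y/H_i$ for every chain as in Definition~\ref{def:sc}. Let $z'\in\Pi_Y/H_i$. By the inductive hypothesis there is $z\in\Pi_Y/H_i$ such that $wz$ and $z'$ have the same image in $\Pi_Y/H_{i-1}$. Let $O$ be the orbit of $(wz,z')$ in $(\Pi_Y/H_i)^2$. Since $H_i$ is commensurated in $H_{i-1}$, the fibers of the first projection $O\to\Pi_Y/H_i$ are finite, and they all have the same size. The injection $w$ therefore maps the fiber over $z$ onto the fiber over $wz$. So $z'$ lies in the image of $w$.
\end{proof}

\subsection{Pulling back torsors}\label{ss:torsors}

\begin{notation}
Given representations $W_1,W_2,W_3$ and an equivariant bilinear map $\beta\colon W_1\times W_2\to W_3$, the \emph{Heisenberg group} of $\beta$ is $W_1\times W_2\times W_3$ with multiplication
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+\beta(x,y')).
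\]
Let $\GG$ be a representation or a Heisenberg group, and put $\GG^+=\GG\rtimes G_K$. Scaling stable lattices shows that every compact subset of $\GG^+$ lies in a compact open subgroup. A torsor on $N$ under the pro-\'etale sheaf defined by $\GG$ is the same as a pro-\'etale $\GG^+$-torsor $P\to N$ together with an identification of the $G_K$-torsor $P/\GG$ with the tower $N_{\Kbar}$.
\end{notation}

\begin{lemma}\label{lem:torsors}
Let $N\in\CC$. For every $\GG^+$-torsor $P\to N$ and every compact open subgroup $\KK\subset\GG^+$, the quotient $P/\KK$ is an object of $\CC$. The functor
\[
P\mapsto P_{\ybar}=\lim_{\KK}\,(P/\KK)_{\ybar}
\]
is an equivalence from $\GG^+$-torsors on $N$ to $\GG^+$-torsors over the discrete set $N_{\ybar}$ with a compatible continuous action of $\Pi^{\CC}$.
\end{lemma}

\begin{proof}
Let $U\subset N$ be an affinoid domain. Then $P|_U$ is trivialized by an affinoid pro-\'etale cover $U'\to U$. The descent cocycle is a continuous map on the quasicompact space $|U'\times_UU'|$, so it takes values in a compact open subgroup $\KK_0$. Thus $P|_U$ is induced from a $\KK_0$-torsor, and $(P/\KK)|_U$ is a disjoint union of finite \'etale covers of $U$. If $N$ is connected, then over a small affinoid neighborhood of any point of $Y$ it is a disjoint union of finite \'etale covers, and these are affinoid. Hence $P/\KK\to Y$ is a covering. In general, $P/\KK\in\Cov(Y)$.

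Let $z\in N_{\ybar}$ have stabilizer $H$. A point of $P_{\ybar}$ above $z$ determines a continuous homomorphism $\theta\colon H\to\GG^+$. Its image in $(P/\KK)_{\ybar}$ has stabilizer $\theta^{-1}(\KK)$, which is commensurated in $H$ because $\KK$ is compact open. So $P/\KK\in\CC$, and $\Pi^{\CC}$ acts continuously on $P_{\ybar}$.

Conversely, let $S$ be an equivariant torsor over $N_{\ybar}$. By Recollection~\ref{rec:dJ}, the discrete sets $S/\KK$ give a tower of objects over $N$, with surjective finite \'etale transition maps and a right action of $\GG^+$ on the tower. Its limit is a pro-\'etale cover of $N$. It is a torsor, because the required isomorphisms can be checked on fibers. The two constructions are mutually inverse.
\end{proof}

\begin{construction}\label{con:pullback}
Let $X$ be a connected $K$-analytic space and $\phi\colon\Pi_X\to\Pi^{\CC}$ a continuous homomorphism over $G_K$. Restricting actions along $\phi$ gives a functor
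\[
\phi^*\colon\CC\to\Cov(X).
\]
It preserves finite limits, disjoint unions and surjections, and $\phi^*Y_L=X_L$. By Lemma~\ref{lem:torsors} it carries $\GG$-torsors on $N$ to $\GG$-torsors on $\phi^*N$, naturally in $N$ and $\GG$. In particular, for every representation $W$ we obtain a $\Qp$-linear map
\[
\phi^*\colon H^1(N,W)\to H^1(\phi^*N,W).
\]

Given a morphism $F\colon X\to Y$, we say that a natural transformation $w\colon\phi^*\to F^*$ is \emph{over $K$} if it is the identity on constant objects. We then write $F_N$ for the composite $\phi^*N\to F^*N\to N$.
\end{construction}

\begin{lemma}\label{lem:pullback}
In the situation of Construction~\ref{con:pullback}, let $N\in\CC$.
\begin{enumerate}
\item If $N$ lies over $Y_L$ and $\psi\in H^1(L,W)$, then $\phi^*$ sends the pullback of $\psi$ to $N$ to the pullback of $\psi$ to $\phi^*N$.
\item Let $\xi_i\in H^1(N,W_i)$ for $i=1,2$, and let $\beta\colon W_1\times W_2\to W_3$ be equivariant and bilinear. If $\beta(\xi_1\cup\xi_2)=0$, then $\beta(\phi^*\xi_1\cup\phi^*\xi_2)=0$.
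\item If $w\colon\phi^*\to F^*$ is a natural transformation over $K$, then $\phi^*\xi=F_N^*\xi$ for all $\xi\in H^1(N,W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the tower defining the torsor is obtained by fiber product from a tower of constant objects. For (2), recall that the obstruction to lifting a $(W_1\times W_2)$-torsor to the Heisenberg group is, up to sign, $\beta(\xi_1\cup\xi_2)$; see \cite[\S2]{PR}. Now apply $\phi^*$ to a lift. For (3), let $P$ represent $\xi$. The maps $F_{P/\KK}$ assemble to a morphism of $W^+$-torsors $\phi^*P\to F_N^*P$. It respects the identifications with the constant tower because $w$ is over $K$.
\end{proof}

By taking direct sums, we see from (2) that $\phi^*$ also preserves equalities between two cup products.

\section{Coverings of Stein spaces}\label{sec:stein}

The goal of this section is to provide a cofinal supply of coverings that are determined by their rings of functions. In \S\ref{ss:exhaustion} we exhaust a covering of a Stein space by attaching one affinoid at a time. In \S\ref{ss:vanishing} we deduce the Stein property, and in \S\ref{ss:consequences} we draw the consequences that we need. Until \S\ref{ss:consequences}, the ground field is an arbitrary complete extension $k$ of $\Qp$.

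\begin{recollection}\label{rec:stein}
An analytic space $M$ is \emph{Stein} if it has no boundary and is the union of affinoid domains $M_0\subset M_1\subset\cdots$, each a Weierstrass domain in the next and contained in its interior. In this case $\OO(M)$ is dense in each $\OO(M_m)$, and coherent sheaves on $M$ have no higher cohomology \cite[Satz 2.4]{KiehlB}. Conversely, let $M$ be separated, without boundary, and countable at infinity. If coherent sheaves on $M_{k'}$ have no higher cohomology for every complete extension $k'$ of $k$, then $M$ is Stein \cite[Theorem 1.12]{MP}.
\end{recollection}

\subsection{An exhaustion by bumps}\label{ss:exhaustion}

For a set $E$ of functions, write $\|E\|(x)=\sup_{e\in E}|e(x)|$.

\begin{lemma}\label{lem:functions}
Let $M$ be Stein and let $\mathcal V$ be an open cover of $M$. There is a sequence $f=(f_i)$ in $\OO(M)$, tending to $0$ uniformly on compact sets and with $\|f\|\geq1$ everywhere, such that the sets
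\[
U_i=\{x\in M:|f_i(x)|\geq p^{-2}\|f\|(x)\}
\]
form a locally finite cover of $M$ by affinoid domains, each contained in a member of $\mathcal V$.
\end{lemma}

\begin{proof}
Put $M_m=\varnothing$ for $m<0$, and let $S_m$ be the complement in $M_m$ of the interior of $M_{m-1}$. It is compact and disjoint from $M_{m-2}$. For each $m\geq0$ we choose two finite subsets of $\OO(M)$.

The first is a set $E_m$ without common zero on $M_m$, such that for each $e\in E_m$ the set
\[
\{x\in M_m:|e(x)|\geq p^{-2}\|E_m\|(x)\}
\]
lies in a member of $\mathcal V$. To find it, refine $\mathcal V$ on $M_m$ by a standard rational cover \cite[8.2.2]{BGR}. This gives a finite set $E\subset\OO(M_m)$ without common zero such that each set $\{|e|=\|E\|\}$ lies in a member of $\mathcal V$. By compactness the same holds for $\{|e|\geq\lambda^{-1}\|E\|\}$ for some $\lambda>1$. Raise the elements of $E$ to a large power, and then approximate them closely by global functions.

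The second is a set $E'_m$ with $\|E'_m\|<1$ on $M_{m-2}$ and $\|E'_m\|>1$ on $S_m$. The Weierstrass domain $M_{m-2}\subset M_m$ is defined by finitely many inequalities $|g|\leq1$, and by density we can take the $g$ global. The functions $pg^n$ work for large $n$.

Now define $\Lambda_m=\{eg^{n_m}:e\in E_m,\ g\in E'_m\}$ inductively, taking $n_m$ so large that
\[
\|\Lambda_m\|<p^{-2-m}\ \text{ on }M_{m-2},\qquad
\|\Lambda_m\|>p^2\max(1,\|\Lambda_0\|,\dots,\|\Lambda_{m-1}\|)\ \text{ on }S_m .
\]
Let $f$ enumerate the union of the $\Lambda_m$. Then $f_i\to0$ on compact sets and $\|f\|\geq1$. In particular the supremum $\|f\|$ is attained at every point, so the $U_i$ cover $M$.

Suppose that $f_i=eg^{n_m}\in\Lambda_m$. Then $U_i$ misses $M_{m-2}$ and all $S_{m'}$ with $m'>m$. So $U_i\subset M_m\smallsetminus M_{m-2}$, which gives local finiteness. On $M_m$ only finitely many $f_j$ contribute to $\|f\|$, so $U_i$ is a rational domain of $M_m$. Finally, on $U_i$ we have $g\neq0$ and hence $|e|\geq p^{-2}\|E_m\|$. So $U_i$ lies in a member of $\mathcal V$.
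\end{proof}

\begin{proposition}\label{prop:bumps}
Let $\pi\colon N\to M$ be a connected covering of a Stein space. There are compact analytic domains $\varnothing=Q_0\subset Q_1\subset\cdots$ with union $N$ such that:
\begin{enumerate}
\item Each $Q_a$ lies in the interior of a later one.
\item For each $a$ we have $Q_{a+1}=Q_a\cup B_a$, where $B_a$ is an affinoid domain and $Q_a\cap B_a$ is a Weierstrass domain of $B_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cover $M$ by open sets over which $N$ is a disjoint union of finite \'etale covers. Since $M$ is paracompact and Hausdorff, this cover has an open star refinement $\mathcal V$. Apply Lemma~\ref{lem:functions} to $\mathcal V$, and regard the $f_i$ also as functions on $N$.

Let $\Sigma_i$ be the union of those $U_{i'}$ that meet $U_i$. The $\Sigma_i$ form a locally finite family of compact sets, each contained in one of the original open sets. So $\pi^{-1}(\Sigma_i)$ can be partitioned into nonempty compact subsets that are open in it. Choose such partitions, and let $(N_j)_{j\in J}$ be the family of all the pieces, where $N_j$ lies over $\Sigma_{i(j)}$. This is a locally finite cover of $N$ by compact sets.

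Join $j$ and $j'$ by an edge if $N_j$ meets $N_{j'}$. The resulting graph is locally finite, and it is connected because $N$ is. Let $n_j$ be the distance from $j$ to a fixed vertex. For a sequence of integers $t=(t_i)$ with $|t_i-t_{i'}|\leq1$ for all $i,i'$, put
\[
Q(t)=\{z\in N:\ |f_{i(j)}(z)|\leq p^{\,t_{i(j)}-n_j}\text{ for all }j\text{ with }z\in N_j\}.
\]

\emph{Step 1: membership of $z$ in $Q(t)$ depends only on the conditions for those $j$ with $\pi(z)\in U_{i(j)}$.} Choose $i_0$ with $|f_{i_0}(z)|=\|f\|(z)$. Then $\pi(z)\in U_{i_0}$, so $z$ lies in a piece $N_{j_0}$ with $i(j_0)=i_0$. Suppose that the condition for $j_0$ holds, that $z\in N_j$, and that $\pi(z)\notin U_{i(j)}$. Since $|n_j-n_{j_0}|\leq1$,
\[
|f_{i(j)}(z)|<p^{-2}\|f\|(z)\leq p^{\,t_{i_0}-n_{j_0}-2}\leq p^{\,t_{i(j)}-n_j}.
\]
So the condition for $j$ holds as well.

\emph{Step 2: $Q(t)$ is a compact analytic domain.} If $z\in Q(t)$, then $\|f\|\geq1$ gives $n_{j_0}\leq\max_it_i$. So $Q(t)$ lies in a finite union of pieces, and it is empty if all $t_i$ are negative.

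Let $B$ be a connected component of $\pi^{-1}(U_i)$. It is finite over $U_i$, hence affinoid. If $U_{i'}$ meets $U_i$, then $U_i\subset\Sigma_{i'}$, so $B$ lies in a single piece $N_{j'}$ over $\Sigma_{i'}$. By Step 1, $Q(t)\cap B$ is the Weierstrass domain of $B$ defined by the finitely many inequalities
\begin{equation}\label{eq:weierstrass}
|f_{i'}|\leq p^{\,t_{i'}-n_{j'}}\qquad(U_{i'}\cap U_i\neq\varnothing).
\end{equation}
The components $B$, for varying $i$, form a locally finite cover of $N$. So $Q(t)$ is a finite union of affinoid domains.

\emph{Step 3: the chain.} Write $Q(\nu)$ for the domain attached to the constant sequence $\nu\in\ZZ$. The $Q(\nu)$ exhaust $N$, and local finiteness of the pieces shows that $Q(\nu)$ lies in the interior of $Q(\nu+1)$. Only finitely many sets $\pi^{-1}(U_i)$ meet $Q(\nu+1)$. By Step 1, we can pass from $Q(\nu)$ to $Q(\nu+1)$ by raising the corresponding $t_i$ from $\nu$ to $\nu+1$, one at a time.

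Suppose that $t'$ arises from $t$ by raising $t_i$. By Step 1,
\[
Q(t')=Q(t)\cup\bigl(Q(t')\cap\pi^{-1}(U_i)\bigr).
\]
By Step 2, the second set is a finite disjoint union of affinoid domains, hence is affinoid. By \eqref{eq:weierstrass}, its intersection with $Q(t)$ is a Weierstrass domain in it. Concatenating these steps for $\nu\geq-1$ gives the required sequence.
\end{proof}

\subsection{Vanishing of coherent cohomology}\label{ss:vanishing}

We use the Cartan--Serre finiteness argument in the form given to it by Kiehl.

\begin{lemma}\label{lem:finiteness}
Let $N$ be an analytic space without boundary, $\FF$ a coherent sheaf, and $Q\subset Q'$ compact analytic domains with $Q$ in the interior of $Q'$. If $H^1(Q',\FF)\to H^1(Q,\FF)$ is surjective, then $H^1(Q,\FF)$ is finite-dimensional.
\end{lemma}

\begin{proof}
As $N$ has no boundary, there are finitely many pairs of affinoid domains $A_i\Subset A'_i\subset Q'$, relatively compact over $k$, such that the $A_i$ cover $Q$. Let $\mathfrak A'=(A'_i)$, and let $\mathfrak B$ be a finite affinoid cover of $Q$ refining $(A_i)$. The restriction map on \v Cech cocycles $u\colon Z^1(\mathfrak A',\FF)\to Z^1(\mathfrak B,\FF)$ is completely continuous. The hypothesis implies that
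\[
u+d\colon Z^1(\mathfrak A',\FF)\oplus C^0(\mathfrak B,\FF)\to Z^1(\mathfrak B,\FF)
\]
is surjective. By Schwartz's theorem, a completely continuous perturbation of a surjection of Banach spaces has finite-dimensional cokernel. Hence so does $d$. For the functional analysis used here, see \cite{KiehlF} or \cite[\S6.4]{Bosch}.
\end{proof}

\begin{theorem}\label{thm:stein}
Every connected covering $N$ of a Stein space is Stein.
\end{theorem}

\begin{proof}
Take $Q_a$ and $B_a$ as in Proposition~\ref{prop:bumps}, and let $\FF$ be a coherent sheaf on $N$. Since $B_a$ and $Q_a\cap B_a$ are affinoid, the Mayer--Vietoris sequence gives isomorphisms $H^q(Q_{a+1},\FF)\cong H^q(Q_a,\FF)$ for $q\geq2$ and an exact sequence
\[
\FF(Q_a)\oplus\FF(B_a)\xrightarrow{\ d\ }\FF(Q_a\cap B_a)\to H^1(Q_{a+1},\FF)\to H^1(Q_a,\FF)\to0 .
\]
Thus all restriction maps on $H^1$ are surjective, and Lemma~\ref{lem:finiteness} shows that all the spaces $H^1(Q_a,\FF)$ are finite-dimensional. The map of Banach spaces $d$ then has image of finite codimension, so its image is closed. The image is also dense, because $Q_a\cap B_a$ is a Weierstrass domain of $B_a$. Hence $d$ is surjective. Starting from $Q_0=\varnothing$, we get $H^q(Q_a,\FF)=0$ for all $a$ and all $q\geq1$.

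Next, $\FF(Q_{a+1})$ is dense in $\FF(Q_a)$. Indeed, given $u\in\FF(Q_a)$, choose $v\in\FF(B_a)$ with $d(u,v)$ small. By the open mapping theorem, $d(u,v)=d(u',v')$ with $u'$ and $v'$ small. Then $u-u'$ and $v-v'$ glue to a section over $Q_{a+1}$ that approximates $u$. It follows that $\lim^1_a\FF(Q_a)=0$, and therefore $H^q(N,\FF)=0$ for all $q\geq1$.

The same argument applies to every connected component of $N_{k'}$, for every complete extension $k'$ of $k$. The space $N$ is separated, without boundary, and countable at infinity. So Recollection~\ref{rec:stein} completes the proof.
\end{proof}

\subsection{Consequences}\label{ss:consequences}

We return to the ground field $K$. The next lemma is the analogue of a standard fact about complex Stein algebras.

\begin{lemma}\label{lem:steinalgebra}
Let $N$ be Stein and let $X$ be a reduced analytic space. Every $K$-algebra homomorphism $\OO(N)\to\OO(X)$ is induced by a unique morphism $X\to N$.
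\end{lemma}

\begin{proof}
Global functions separate the $\Kbar$-points of $N$, which gives uniqueness. So we may assume that $X=\MM(A)$ is affinoid.

First consider a homomorphism $\mu\colon\OO(N)\to L$. Let $Z\subset N$ be a closed analytic subset of dimension $e>0$. On each $e$-dimensional irreducible component, choose two rigid points that lie on no other component. These points form a closed discrete set, so there is $g\in\OO(N)$ taking the values $0$ and $1$ on each pair. Let $P$ be the minimal polynomial of $\mu(g)$ over $K$. Then $P(g)\in\ker(\mu)$, and $P(g)$ does not vanish identically on any of these components. By induction we find $g_1,\dots,g_r\in\ker(\mu)$ whose zero locus is discrete.

By the vanishing of coherent cohomology, $\OO(N)/(g_1,\dots,g_r)$ is a product $\prod_{n\in I}R_n$ of finite local $K$-algebras, one for each zero, where $I\subset\ZZ$. Let $u=(n)_{n\in I}$, and let $P$ be the minimal polynomial of $\mu(u)$. Since $P(u)$ is not a unit, $P$ has a root $n\in I$. Hence $\mu(u-n)=0$. As $u-n$ generates the kernel of the projection to $R_n$, the map $\mu$ is evaluation at an $L$-point of $N$. In particular, it is continuous.

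Now let $\alpha\colon\OO(N)\to A$ be arbitrary. Its composite with the evaluation at each rigid point is continuous, and $A$ is reduced. So $\alpha$ has closed graph and is continuous. It is therefore bounded with respect to the norm of some $\OO(N_m)$, where $(N_m)$ is a Stein exhaustion. By density it extends to $\OO(N_m)$, and this gives a morphism $X\to N_m\subset N$.
\end{proof}

\begin{recollection}[the Gross--Hopkins covering]\label{rec:GH}
Let $D^n$ be the open unit polydisc. Gross and Hopkins \cite[\S23]{GH} construct an \'etale morphism $\Phi\colon D^n\to\PP^{n,\an}$ over $\Qp$, given by $n+1$ analytic functions without common zero. Over $C$, it identifies $D^n$ with a connected component of the space of lattices in a $\Qp$-local system of rank $n+1$ \cite[Proposition 7.2]{dJ}. Hence $\Phi_C$ is a covering. Since stabilizers of lattices are compact open, the connected components of the fiber square of $\Phi_C$ are finite over $D^n_C$.

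Both properties descend to $K$. The first says that preimages of small affinoid neighborhoods have compact components, and this passes to the quotient by the compact group $G_K$. The second descends because each component of the fiber square has finitely many geometric components. Thus $\Phi_K$ is a covering whose stabilizers are commensurated.
\end{recollection}

\begin{proposition}\label{prop:qp}
Let $Y$ be a connected quasi-projective $K$-scheme. Then $\Cov^{\subc}(Y^{\an})$ contains a connected Stein space.
\end{proposition}

\begin{proof}
After blowing up, $Y$ is the complement of an effective Cartier divisor in a projective scheme. So there is an affine morphism of finite type $j\colon Y\to\PP^n$. The algebra $j_*\OO_Y$ is generated by a coherent subsheaf, which is a quotient of some $\OO(-r)^{\oplus m}$. Hence $Y$ is a closed subscheme of the total space of $\OO(r)^{\oplus m}$. Since $\Phi^*\OO(1)$ is trivial, $Y^{\an}\times_{\PP^{n,\an}}D^n$ is a closed analytic subspace of $D^n\times\Aff^{m,\an}$, and so is Stein. It lies in $\Cov^{\subc}(Y^{\an})$ by Recollection~\ref{rec:GH}. Take any connected component.
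\end{proof}

\section{A reciprocity law for analytic functions}\label{sec:reciprocity}

The purpose of this section is to express the ring structure on analytic functions in terms of $H^1$ and cup products. In \S\ref{ss:classes} we attach a cohomology class to a function. In \S\ref{ss:sen} we recover a function from a class. The reciprocity law and its main consequence are proved in \S\ref{ss:law}.

\subsection{From functions to classes}\label{ss:classes}

Let $\chi$ be the cyclotomic character, and put $\ell=\log\chi\in H^1(\Qp,\Qp)$. We use the same symbol for a Galois cohomology class and for its pullback to an analytic space.

\begin{recollection}\label{rec:tate}
By Tate \cite{Tate}, the groups $H^0(L,C(n))$ and $H^1(L,C(n))$ vanish for $n\neq0$, while $H^0(L,C)=L$ and $H^1(L,C)=L\ell$. More generally, call an affinoid $U$ \emph{small} if it has a map to a torus that is a composite of rational embeddings and finite \'etale maps. Smooth spaces are covered by small affinoids, and closed discs of radius $p^n$ are small. For small $U$ we have $H^0(U,\Ohat)=\OO(U)$, and $H^1(U,\Ohat)$ is the free $\OO(U)$-module on $\ell$. This follows from \cite[Proposition 6.16(ii)]{Sch} and the graded Poincar\'e lemma \cite[Corollary 6.13]{Sch}.
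\end{recollection}

\begin{recollection}
On an analytic space $N$, let $\mathcal U$ be the pro-\'etale sheaf of sequences $(u_n)_{n\geq0}$ in $\Ohat$ with $u_0-1$ topologically nilpotent and $u_{n+1}^p=u_n$. The map $(u_n)\mapsto\log u_0$ gives an exact sequence of sheaves of $\Qp$-vector spaces
\begin{equation}\label{eq:fundamental}
0\to\Qp(1)\to\mathcal U\to\Ohat\to0,
\end{equation}
functorial in $N$. Surjectivity holds because $p^mf$ has an exponential locally for large $m$, and compatible $p$-power roots exist on a pro-\'etale cover. Over a field, $u\mapsto\log[u]$ identifies \eqref{eq:fundamental} with Fontaine's fundamental sequence, and maps it to $0\to tB_{\dR}^+\to B^+_{\dR}\to C\to0$.

We write $\delta$ for the connecting maps of \eqref{eq:fundamental} and of its tensor products with representations. For $f\in\OO(N)$, put $\kappa(f)=\delta(f)\in H^1(N,\Qp(1))$. If $f$ is small enough, this is the Kummer class of $\exp(f)$.
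\end{recollection}

\begin{construction}
The space $H^1(\Qp,\Qp(-1))$ is one-dimensional. Fix a nonsplit extension
\[
0\to\Qp\to V\to\Qp(1)\to0
\]
of representations of $G_{\Qp}$, and a perfect equivariant alternating pairing $\omega\colon V\otimes V\to\Qp(1)$. Write $\langle\xi,\xi'\rangle=\omega(\xi\cup\xi')$. By Recollection~\ref{rec:tate}, there is a unique invariant element $a\in C\otimes V(-1)$ lifting $1\in C$. Define
\[
b\colon V\to C,\qquad b(v)=\omega(a\otimes v).
\]
On every analytic space, $a$ gives a section of $\Ohat\otimes V(-1)$, and $b$ gives a map $V\to\Ohat$. For $f\in\OO(N)$, put
\[
c(f)=\delta(fa)\in H^1(N,V).
\]
This class is $\Qp$-linear in $f$ and functorial in $N$. Finally, define $\sigma\colon H^1(L,V)\to L$ by the formula $b(\psi)=\sigma(\psi)\ell$.
\end{construction}

\begin{lemma}\label{lem:normalization}
There is $\nu\in\Qp^\times$ such that $\sigma(c(z))=\nu z$ for all $L$ and all $z\in L$.
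\end{lemma}

\begin{proof}
Let $\partial$ be the connecting map of the sequence
\[
0\to C\otimes V\to(B_{\dR}^+/t^2)\otimes V(-1)\to C\otimes V(-1)\to0 .
\]
The image of $c(z)$ in $H^1(L,C\otimes V)$ is $\partial(za)$. This equals $z\,\partial(a)$, since $B_{\dR}^+$ is an $L$-algebra. Hence $\sigma(c(z))=\nu z$, where $\nu\in\Qp$ is defined by $b(\partial a)=\nu\ell$ in $H^1(\Qp,C)$.

Suppose that $\nu=0$. The $C$-linear extension $b\colon C\otimes V\to C$ is surjective with kernel $C(1)$, so it is injective on $H^1$. Thus $\partial a=0$, and $a$ lifts to an invariant element modulo $t^2$. The further obstructions lie in the groups $H^1(\Qp,C(n)\otimes V(-1))$ for $n\geq2$, which vanish. So $a$ lifts to an invariant element of $B_{\dR}^+\otimes V(-1)$. Its image in $B_{\dR}^+$ is invariant and lifts $1$, hence equals $1$. The class of the extension $V(-1)$ therefore lies in
\[
H^1_g(\Qp,\Qp(-1))=\ker\bigl(H^1(\Qp,\Qp(-1))\to H^1(\Qp,B_{\dR}(-1))\bigr).
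\]
This group is zero \cite[Example 3.9]{BK}, contrary to the choice of $V$.
\end{proof}

From now on we scale $\omega$ so that $\nu=1$.

\begin{lemma}\label{lem:bc}
For every analytic space $N$ and every $f\in\OO(N)$, we have $b(c(f))=f\ell$ in $H^1(N,\Ohat)$.
\end{lemma}

\begin{proof}
By functoriality we may assume that $f$ is the coordinate on $N=\Aff^{1,\an}$. Exhaust $N$ by closed discs $U_n$. The Banach spaces $H^0(U_n,\Ohat)=\OO(U_n)$ have dense transition maps, so $H^1(N,\Ohat)=\lim_nH^1(U_n,\Ohat)$. On $U_n$ we have $b(c(f))=h\ell$ for a unique function $h$. Restricting to rigid points and applying Lemma~\ref{lem:normalization} gives $h=f$.
\end{proof}

\subsection{From classes to functions}\label{ss:sen}

The following is the only place where seminormality is used.

\begin{proposition}\label{prop:sen}
Let $X$ be seminormal and let $\xi\in H^1(X,V)$. There is a unique $\sigma(\xi)\in\OO(X)$ such that
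\[
\sigma(\xi)(x)=\sigma(x^*\xi)\qquad\text{for all }L\text{ and all }x\in X(L).
\]
Moreover, $\sigma$ commutes with pullback, and $\sigma(c(f))=f$.
\end{proposition}

\begin{proof}
Since $X$ is reduced, functions are determined by their values at rigid points. This gives uniqueness and, with Lemma~\ref{lem:normalization}, the last two assertions. It also makes existence a local question. If $X$ is a small affinoid, write $b(\xi)=h\ell$ and take $\sigma(\xi)=h$. This settles the case where $X$ is smooth.

In general, let $X=\MM(A)$. As $A$ is reduced and excellent of characteristic $0$, there is a projective resolution of singularities $Z\to\Spec(A)$ \cite{Temkin}. The space $Z^{\an}$ is smooth, so the pullback of $\xi$ defines a function $h\in\OO(Z^{\an})$. The value of $h$ at a $\Kbar$-point depends only on the image of that point in $X$.

The ring $\OO(Z^{\an})$ is reduced, contains $A$, and is finite over $A$ \cite{KiehlF}. Consider its subring $A[h]$. The map $Z^{\an}\to\MM(A[h])$ is proper and dominant, hence surjective on $\Kbar$-points. So $\MM(A[h])\to\MM(A)$ is bijective on $\Kbar$-points. It follows that the diagonal of the finite surjection $\Spec(A[h])\to\Spec(A)$ is surjective on closed points, and hence surjective, since these schemes are Jacobson. Thus the map is a universal homeomorphism. In characteristic $0$, it induces isomorphisms on residue fields. A seminormal ring has no proper reduced extension of this kind \cite[\S\S2--3]{Swan}, so $h\in A$.
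\end{proof}

\subsection{The reciprocity law}\label{ss:law}

\begin{proposition}\label{prop:reciprocity}
Let $N$ be an analytic space over $L$. For $f,g\in\OO(N)$ and $\psi\in H^1(L,V)$, the following identities hold in $H^2(N,\Qp(1))$:
\begin{align}
\langle c(f),\psi\rangle&=\kappa(\sigma(\psi)f)\cup\ell,\label{eq:linear}\\
\langle c(f),c(g)\rangle&=\kappa(fg)\cup\ell.\label{eq:quadratic}
\end{align}
\end{proposition}

\begin{proof}
Let $\xi\in H^1(N,V)$ satisfy $b(\xi)=h\ell$ with $h\in\OO(N)$. Connecting maps commute with cup product on the right. Therefore
\[
\langle c(f),\xi\rangle=\delta\bigl(\omega(fa\cup\xi)\bigr)=\delta\bigl(f\,b(\xi)\bigr)=\delta(fh\ell)=\kappa(fh)\cup\ell .
\]
Apply this with $\xi=\psi$ and $h=\sigma(\psi)$. Then apply it with $\xi=c(g)$ and $h=g$, using Lemma~\ref{lem:bc}.
\end{proof}

\begin{proposition}\label{prop:multiplicative}
Let $N$ be an analytic space over $L$. Suppose given $\Qp$-linear maps $r\colon H^1(N,W)\to H^1(L,W)$ for $W=V$ and $W=\Qp(1)$ with the following properties:
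\begin{enumerate}
\item $r(\psi)=\psi$ for every $\psi\in H^1(L,W)$.
\item If $\langle\xi,\xi'\rangle=\eta\cup\ell$ on $N$, then $\langle r\xi,r\xi'\rangle=r\eta\cup\ell$.
\end{enumerate}
Then $f\mapsto\sigma(r\,c(f))$ is an $L$-algebra homomorphism $\OO(N)\to L$.
\end{proposition}

\begin{proof}
Let $\inv\colon H^2(L,\Qp(1))\cong\Qp$ be the invariant map, and define a $\Qp$-linear functional on $\OO(N)$ by
\[
\lambda(f)=\inv(r\kappa(f)\cup\ell).
\]
For $z\in L$, property (1) gives $\lambda(z)=\inv(\kappa(z)\cup\ell)$. By local class field theory, for small $z$ this is, up to sign, the value of $\ell$ on the image of $\exp(z)$ under the reciprocity map. The character $\ell$ is infinitely ramified, so $\lambda|_L\neq0$. Hence $(z,z')\mapsto\lambda(zz')$ is a perfect $\Qp$-bilinear pairing on $L$. For each $f$ there is thus a unique $m(f)\in L$ with
\[
\lambda(z\,m(f))=\lambda(zf)\qquad\text{for all }z\in L.
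\]
The map $m$ is $L$-linear, and $m(1)=1$.

Let $\psi\in H^1(L,V)$. Using \eqref{eq:linear} first on $N$ and then on $\MM(L)$, we get
\[
\inv\langle r\,c(f),\psi\rangle=\lambda(\sigma(\psi)f)=\lambda(\sigma(\psi)m(f))=\inv\langle c(m(f)),\psi\rangle .
\]
By local Tate duality, the pairing on $H^1(L,V)$ is perfect. So $r\,c(f)=c(m(f))$, and applying $\sigma$ gives $\sigma(r\,c(f))=m(f)$.

It remains to show that $m$ is multiplicative. For $z\in L$, use \eqref{eq:quadratic} first on $N$ and then on $\MM(L)$:
\[
\lambda(zfg)=\inv\langle r\,c(zf),r\,c(g)\rangle=\inv\langle c(z\,m(f)),c(m(g))\rangle=\lambda(z\,m(f)m(g)).
\]
Hence $m(fg)=m(f)m(g)$.
\end{proof}

\section{Reconstruction for spaces with a Stein covering}\label{sec:proof}

In \S\ref{ss:morphism} we attach a morphism of spaces to a homomorphism of fundamental groups. In \S\ref{ss:groups} we translate the result into group theory and prove the statements of the introduction.

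\subsection{Constructing the morphism}\label{ss:morphism}

Let $X$ and $Y$ be connected $K$-analytic spaces with $X$ seminormal, and let $\phi\colon\Pi_X\to\Pi^{\CC}$ be a continuous homomorphism over $G_K$. For $N\in\CC$, the space $\phi^*N$ is seminormal. So we can define
\[
\phi^\sharp\colon\OO(N)\to\OO(\phi^*N),\qquad\phi^\sharp(f)=\sigma(\phi^*c(f)).
\]

\begin{lemma}\label{lem:ringmap}
The map $\phi^\sharp$ is a $K$-algebra homomorphism, natural in $N$. If $N$ lies over $Y_L$, then $\phi^\sharp$ is $L$-linear.
\end{lemma}

\begin{proof}
Naturality follows from that of $c$, $\phi^*$ and $\sigma$. Since $\phi^*N$ is reduced, it suffices for the first claim to show that $f\mapsto\phi^\sharp(f)(x)$ is a $K$-algebra homomorphism for each $x\in(\phi^*N)(L)$. By naturality we may replace $N$ by $N\times_YY_L$, and $x$ by its tautological lift. Lemma~\ref{lem:pullback}(1) and (2) now show that $r=x^*\phi^*$ satisfies the hypotheses of Proposition~\ref{prop:multiplicative}. Finally, if $N$ lies over $Y_L$ and $z\in L$, then $\phi^\sharp(z)=\sigma(c(z))=z$ by Lemma~\ref{lem:pullback}(1).
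\end{proof}

\begin{theorem}\label{thm:pair}
Assume that $\CC$ contains a connected Stein space $N_0$. Then there is a unique pair $(F,w)$ consisting of a morphism $F\colon X\to Y$ and a natural transformation $w\colon\phi^*\to F^*$ over $K$. Moreover, $F_N^*f=\phi^\sharp(f)$ for all $N\in\CC$ and all $f\in\OO(N)$.
\end{theorem}

\begin{proof}
Let $\CC_0\subset\CC$ consist of the objects that admit a map to $N_0$. Their connected components are Stein by Theorem~\ref{thm:stein}. Applying Lemmas~\ref{lem:ringmap} and~\ref{lem:steinalgebra} componentwise, we get morphisms $F_N\colon\phi^*N\to N$ inducing $\phi^\sharp$, natural in $N\in\CC_0$.

For arbitrary $N\in\CC$, put $N'=N\times_YN_0$ and $N''=N'\times_NN'$. Both lie in $\CC_0$. The map $\phi^*N'\to\phi^*N$ is \'etale and surjective, and its fiber square is $\phi^*N''$. By naturality, the composite $\phi^*N'\to N'\to N$ has the same pullback along the two projections. So it descends to a unique morphism $F_N\colon\phi^*N\to N$. These morphisms are natural in $N$ and extend the previous ones. Put $F=F_Y$. The $F_N$ then define a natural transformation $w\colon\phi^*\to F^*$. It is over $K$ by the last assertion of Lemma~\ref{lem:ringmap}.

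Conversely, let $(F,w)$ be any pair as in the statement. By Lemma~\ref{lem:pullback}(3),
\[
\phi^\sharp(f)=\sigma(F_N^*c(f))=\sigma(c(F_N^*f))=F_N^*f .
\]
This determines $F_N$ for $N\in\CC_0$, and hence, by descent, for all $N$.
\end{proof}

We call $F$ the \emph{morphism attached to $\phi$}.

\begin{observation}\label{obs:functorial}
Let $Y$ be geometrically connected. By the uniqueness in Theorem~\ref{thm:pair}, the morphism attached to any conjugate of $F_*$ is $F$. Pairs $(F,w)$ can also be composed. Hence the morphism attached to a composite of two homomorphisms is the composite of the attached morphisms, whenever both homomorphisms admit such a pair. In particular, if $x\in X(L)$ induces $s_x\colon G_L\to\Pi_X$, then the point attached to $\phi s_x$ is $F(x)$.
\end{observation}

\subsection{Proof of the main results}\label{ss:groups}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
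The category $\Cov^{\subc}(Y)$ contains a connected Stein space. This is clear if $Y$ is Stein, and is Proposition~\ref{prop:qp} otherwise. So Theorem~\ref{thm:pair} applies to both choices of $\CC$.

Given $\phi\colon\Pi_X\to\Pi^{\CC}$, let $(F,w)$ be the associated pair, and choose an isomorphism of fiber functors defining $F_*$. The fiber of $w$ at the base point of $X$ is then an endomorphism $\bar w$ of the fiber functor of $\CC$. It is the identity on constant objects, and
\begin{equation}\label{eq:intertwine}
\bar w\circ\phi(g)=F_*(g)\circ\bar w\qquad\text{for all }g\in\Pi_X .
\end{equation}

\emph{Proof of (2).} Start with a homomorphism $\Pi_X^{\subc}\to\Pi_Y^{\subc}$, and let $\phi$ be its restriction to $\Pi_X$. By Lemma~\ref{lem:endomorphisms}(2), $\bar w$ is an element of $\ker(\Pi_Y^{\subc}\to G_K)$. By \eqref{eq:intertwine} it conjugates $\phi$ to $F_*$. Since $\Pi_X$ has dense image in $\Pi_X^{\subc}$, this proves surjectivity. Injectivity follows from Observation~\ref{obs:functorial}.

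\emph{Existence in (1).} Let $g_1,\dots,g_n\in\Pi_X$, and let $H\subset\Pi_Y$ be an open subgroup. Write $z$ for the identity coset in $\Pi_Y/H$. By Lemma~\ref{lem:endomorphisms}(1), some $\gamma\in\Delta_Y$ agrees with $\bar w$ on $z$ and on all $\phi(g_i)z$. Then \eqref{eq:intertwine} gives
\[
\gamma^{-1}F_*(g_i)\gamma\in\phi(g_i)H\qquad\text{for all }i.
\]
So $\phi$ is a limit of conjugates of $F_*$.

\emph{Uniqueness in (1).} Suppose that $\phi$ is also a limit of conjugates of $F'_*$. Since $X$ is reduced, it suffices to show that $y=F(x)$ and $y'=F'(x)$ agree for each $x\in X(L)$. We are free to enlarge $L$. The homomorphism $s=\phi s_x$ has attached point $y$. It is the limit of a net $s_\alpha$ of conjugates of $F'_*s_x$, each with attached point $y'$.

Choose a connected Stein covering $N$ of $Y$ and a point $z\in N_{\ybar}$. Enlarge $L$ so that $s(G_L)$ fixes $z$. Then replace $N$ by the component of $N\times_YY_L$ containing the tautological lift of $z$. The stabilizer $H$ of $z$ is open, and $G_L$ is topologically finitely generated. So we may assume that every $s_\alpha$ takes values in $H$.

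For $t=s$ or $t=s_\alpha$, the fixed point $z$ defines an $L$-point of $t^*N$. Let $\mu_t(f)$ be the value of $t^\sharp(f)$ at this point. By Theorem~\ref{thm:pair}, $\mu_t$ is evaluation at an $L$-rational point of $N$. This point lies above $y$ if $t=s$, and above $y'$ if $t=s_\alpha$.

Fix $f\in\OO(N)$. By Lemma~\ref{lem:torsors}, the class $c(f)$ gives a continuous cocycle $\theta\colon H\to V$, and $\mu_t(f)=\sigma([\theta\circ t])$. The cocycles $\theta\circ s_\alpha$ converge pointwise to $\theta\circ s$ in the finite-dimensional space $Z^1(G_L,V)$. Therefore $\mu_{s_\alpha}(f)\to\mu_s(f)$. Now suppose that $y\neq y'$. The fibers of $N\to Y_L$ over $y$ and $y'$ are disjoint, closed and discrete. As $N$ is Stein, we can choose $f$ equal to $1$ on the first fiber and to $0$ on the second. This is a contradiction.

\emph{Proof of (3).} Let $\phi\colon\Pi_X\to\Pi_Y$ be an isomorphism over $G_K$. By Observation~\ref{obs:functorial}, the morphisms attached to $\phi$ and $\phi^{-1}$ are mutually inverse. So $F$ is an isomorphism. For connected $N\in\Cov(Y)$, the space $F^*N$ is then connected and $\phi^*N$ is nonempty, so $w_N$ is surjective. By Lemma~\ref{lem:endomorphisms}(1), $\bar w$ is an automorphism, that is, an element of $\Delta_Y$. Thus $\phi$ is conjugate to $F_*$. Injectivity again follows from Observation~\ref{obs:functorial}.
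\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sections}]
For $X=\MM(K)$ we have $\Pi_X=\Pi_X^{\subc}=G_K$, so (1) and (2) follow from Theorem~\ref{thm:main}. In (3), a rational point gives compatible sections of both groups. Conversely, let $s$ be a section of $\Pi_{Y^{\an}}\to G_K$, with associated pair $(y,w)$. On the analytification of a finite \'etale cover of $Y$, the injection $\bar w$ is bijective. So $\bar w$ defines an element of $\ker(\pi_1^{\textup{\'et}}(Y)\to G_K)$. By \eqref{eq:intertwine}, this element conjugates the image of $s$ to the section defined by $y$.
\end{proof}

\begin{remark}
The only property of $Y$ used in the proof of Theorem~\ref{thm:main} is the existence of a Stein covering, which for (2) must lie in $\Cov^{\subc}(Y)$. The theorem therefore also applies to some proper spaces that are not algebraic, such as arbitrary quotients of $(\mathbf G_m^{\an})^g$ by a lattice in $(K^\times)^g$.
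\end{remark}

\end{document}
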